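\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Semisymmetric Expanders from Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a non-elementary, virtually special hyperbolic group maps onto every finite simple group of large enough rank, over every finite field, and with a uniform spectral gap. This applies to all cocompact Fuchsian groups and to all closed hyperbolic $3$-manifold groups. As a consequence, for suitable fixed toroidal facets and vertex-figures, every simple group of large rank is the automorphism group of a regular (or chiral) polytope of type $\{3,6,3\}$, and the medial layer graphs are trivalent semisymmetric expanders. It also follows that the non-abelian finite simple groups form a family of expanders on two generators.
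\end{abstract}

\section{Introduction}

Finite simple groups have long been a favourite place to look for highly symmetric maps, polytopes and graphs. In \cite{mpsw}, Monson, Pisanski, Schulte and Weiss obtained semisymmetric graphs from polytopes of type $\{3,q,3\}$. Their infinite families come from matrix groups of very small degree, or else from residual finiteness. The second method produces infinitely many finite polytopes with given facets and vertex-figures, but says nothing about their groups. Here we show that \emph{all} simple groups of large rank occur, and that the graphs can be taken to be expanders.

Behind this lies an old question: which finite simple groups are quotients of a given group $\Gamma$? Following Higman and Conder \cite{cond}, Everitt \cite{ever} proved that each Fuchsian group maps onto almost all alternating groups. Liebeck and Shalev \cite{lsfuch} conjectured that each Fuchsian group maps onto all classical simple groups of large rank, and indeed that a random homomorphism is onto. Their results concern surfaces of higher genus; further cases, under conditions on $\Gamma$ and on the field, appear in \cite{lst}. For the $(2,3,7)$ triangle group, most classical families are treated in \cite{ltw,lt}. Parker and Rowley \cite{paro} studied the question in small dimension for a Goldschmidt amalgam. Expanders have been constructed from hyperbolic Coxeter groups in \cite{clst}, by means of quotients of bounded rank.

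Our main result, Theorem~\ref{main}, settles the existence part of the Liebeck--Shalev conjecture, for a much larger class of groups. Its point is that it covers every classical family over every field, and that it does so with uniform expansion. We do not address random homomorphisms.

We begin with some notation for the simple groups. By a \emph{space} we mean an object of one of the following kinds: a finite set; a finite vector space; or a finite vector space with a non-degenerate symplectic, hermitian or quadratic form. (A quadratic form is non-degenerate when its polar form is.) Accordingly, $\Cl(V)$ denotes
$$\mathrm{Alt}(V),\quad \mathrm{SL}(V),\quad \mathrm{Sp}(V),\quad \mathrm{SU}(V)\quad\mbox{or}\quad \Omega(V).$$
We write $\perp$ for disjoint union, direct sum or orthogonal sum, as appropriate, and the dimension of a set is its size. If $V=U\perp U'$, we regard $\Cl(U)$ as a subgroup of $\Cl(V)$ which is trivial on $U'$. When $n=\dim V$ is large, $\Cl(V)$ is perfect and its central quotient is simple. We call this quotient a \emph{simple group of degree $n$}. Every alternating or classical simple group of large rank arises in this way.

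A generating set $S$ of a finite group $G$ has \emph{Kazhdan constant} at least $\varepsilon$ if
$$\max_{s\in S}\|vs-v\|\geq\varepsilon\|v\|$$
for all vectors $v$ in every unitary representation of $G$ without non-zero fixed vectors. For generating sets of bounded size, a uniform bound $\varepsilon>0$ says precisely that the Cayley graphs are expanders. We need two known results.

\begin{theorem}\label{known}
There are absolute constants $k_1,\varepsilon_1,c_1>0$ with the following properties, for every alternating or classical simple group $G$.

{\rm (a) \cite{kass,kln}} $G$ has a generating set of size at most $k_1$ with Kazhdan constant at least $\varepsilon_1$.

{\rm (b) \cite{lsdiam}} If $\mathcal{C}$ is a non-trivial conjugacy class and $m\geq c_1\log|G|/\log|\mathcal{C}|$, then $\mathcal{C}^m=G$.
\end{theorem}

We turn now to the infinite groups. A word-hyperbolic group is \emph{virtually special} if some subgroup of finite index is the fundamental group of a compact special cube complex \cite{hw}. Examples are the finitely generated virtually free groups, the cocompact Fuchsian groups, the word-hyperbolic Coxeter groups \cite{hwcox}, and the fundamental groups of closed hyperbolic $3$-manifolds. Indeed, every hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually special \cite{agol}. Recall that a subset of a group is \emph{separable} if it is closed in the profinite topology.

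\begin{theorem}\label{sep}
Let $\Gamma$ be hyperbolic, with a compact special subgroup $\Gamma_0$ of finite index.

{\rm (a) \cite[\S7]{hw}} Each quasiconvex subgroup of $\Gamma_0$ is a retract of a subgroup of finite index in $\Gamma_0$. Each quasiconvex subgroup of $\Gamma$ is separable.

{\rm (b) \cite{mina}} Each product of two quasiconvex subgroups of $\Gamma$ is separable.
\end{theorem}

Finally, we recall what is needed about polytopes, referring to \cite{arp,schwei} for details. A quotient $\langle\rho_0,\ldots,\rho_3\rangle$ of a string Coxeter group is the automorphism group of a regular $4$-polytope, provided that $\langle\rho_0,\rho_1,\rho_2\rangle$ and $\langle\rho_1,\rho_2,\rho_3\rangle$ are groups of regular polyhedra and meet in $\langle\rho_1,\rho_2\rangle$. The rotation groups of chiral or directly regular polytopes have a similar description. The \emph{medial layer graph} is the incidence graph of the $1$-faces and $2$-faces. For a finite regular or chiral polytope of type $\{3,q,3\}$ which is not self-dual, this graph is trivalent and \emph{semisymmetric}, that is, edge-transitive but not vertex-transitive \cite[Thms.~2 and 3]{mpsw}.

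\section{Simple quotients of hyperbolic groups}

This section is devoted to the proof of the following theorem.

\begin{theorem}\label{main}
Suppose that $\Gamma$ is a non-elementary, virtually special hyperbolic group, with a finite generating set $S$. Then there exist $n_0$ and $\varepsilon>0$ such that every simple group $G$ of degree at least $n_0$ admits an epimorphism $\Gamma\to G$ under which the image of $S$ has Kazhdan constant at least $\varepsilon$.

If $\Gamma$ has no non-trivial finite normal subgroup, the epimorphisms can be made injective on any prescribed finite subset (on which $n_0$ and $\varepsilon$ then depend).
\end{theorem}

The plan is to start from a fixed permutation action of $\Gamma$, to replace each point by a large space, and to twist the action along a few disjoint `handles'. The key step is to find a word, independent of $G$, which acts non-trivially at just one place.

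By factoring out the largest finite normal subgroup, we may \emph{assume that $\Gamma$ has no non-trivial finite normal subgroup}. We may also enlarge $S$, as this changes Kazhdan constants by a bounded factor. We take $S=S^{-1}$, let $\Gamma$ act on sets from the right, and view each $\Gamma$-set as a graph with edges $(\xi,s)$ leading from $\xi$ to $\xi s$. Fix a finite set $\mathcal{F}\subset\Gamma\setminus\{1\}$ of elements which are to survive in $G$.

\subsection{Handles.}

The torsion-free group $\Gamma_0$ acts freely and cocompactly, from the left, on a CAT(0) cube complex. Any $\gamma\neq1$ in $\Gamma_0$ has a combinatorial axis \cite{hag}. Choose a vertex $v$ on the axis, a hyperplane crossing the axis, and the half-space which contains $\gamma^iv$ for large $i$. The stabilizer $H$ of this half-space in $\Gamma_0$ acts cocompactly on the hyperplane, and so is quasiconvex.

Write $\Gamma=\Gamma_0T_0$, where $T_0$ is a transversal containing $1$. For $g\in\Gamma_0$ and $t\in T_0$, put $a(Hgt)=1$ if $gv$ lies in the half-space, and $a(Hgt)=0$ otherwise. This defines a function on $\Sigma:=H\backslash\Gamma$. Let $o:=H$ be the base point of $\Sigma$, and put
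$$c(b,g):=a(bg)-a(b)\qquad(b\in\Sigma,\ g\in\Gamma).$$
By cocompactness, each function $c(\cdot,g)$ has finite support. Moreover,
\begin{equation}\label{cross}
a(o\gamma^i)=1\quad\mbox{and}\quad a(o\gamma^{-i})=0\qquad\mbox{for all large } i .
\end{equation}
In particular, $H$ has infinite index. The finitely many edges $(b,s)$ with $c(b,s)\neq0$ form the \emph{cut}, whose \emph{sides} are $a^{-1}(0)$ and $a^{-1}(1)$. Each side has finitely many components, so after enlarging $S$ we may suppose that both sides are connected.

Take a finite presentation of $\Gamma$ on $S$, with relators of length at most $R$, including the words $ss^{-1}$. A normal subgroup inside a quasiconvex subgroup of infinite index is finite, so $\Gamma$ is faithful on $\Sigma$. Hence we can fix a finite set $B\subset\Sigma$ which meets each side in a connected subgraph, and which contains
\begin{itemize}
\item all vertices within distance $R$ of the cut;
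\item closed paths at $o$ whose labels generate $H$;
\item for each $g\in\mathcal{F}$, a path with distinct ends whose label represents $g$.
\end{itemize}
For $b\in B$ write $b=Hg_b$.

\begin{definition}
A {\em handle} in a $\Gamma$-set $\Omega$ is an injection $\kappa:B\to\Omega$ such that $\kappa(bs)=\kappa(b)s$ whenever $s\in S$ and $b,bs\in B$. Its {\em cut} is the image of the cut of $\Sigma$. A {\em marked set} is a finite transitive $\Gamma$-set with a chosen handle.
\end{definition}

Thus $b\mapsto Lg_b$ is a handle in $L\backslash\Gamma$ just when $L$ contains $H$ but none of the elements $g_bg_{b'}^{-1}$ with $b\neq b'$. We call these finitely many elements \emph{forbidden}. None of them lies in $H$.

Handles allow us to modify an action. Let $V$ be the sum of spaces $E_\xi$ ($\xi\in\Omega$), where $E_\xi$ is a copy of a space depending only on the orbit of $\xi$. Let $\pi_0$ be the action of $\Gamma$ on $V$ which permutes the summands. A \emph{site} consists of disjoint handles $\kappa^1,\ldots,\kappa^r$, together with an automorphism $z$, its \emph{label}, of the space
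$$E_{\kappa^1(b)}\perp\cdots\perp E_{\kappa^r(b)}.$$
(We identify these spaces for the various $b\in B$.) Given finitely many disjoint sites, let $Z_s$ act on each such space as $z^{c(b,s)}$, and trivially on all other summands.

\begin{lemma}\label{twist}
The assignment $\pi(s):=Z_s\pi_0(s)$ defines an action of $\Gamma$ on $V$.
\end{lemma}

\textbf{Proof}. Follow a relator from a point of $\Omega$. If the path meets the cut of no site, nothing has changed. Otherwise it is the image, under one of the handles, of a closed path in $B$. The corresponding space returns to itself multiplied by $z^e$, where $e$ is the sum of $c$ along this closed path. This sum is $0$. \hfill$\Box$

\medskip

For example, let $C$ and $D$ be transitive $\Gamma$-sets with handles $\kappa_C,\kappa_D$. Take one-point spaces, and a single site $\{\kappa_C,\kappa_D\}$ labelled by the transposition. We write $C\#D$ for the resulting $\Gamma$-set. It again has a handle, equal to $\kappa_C$ on one side of $B$ and to $\kappa_D$ on the other. It is transitive if $D$ stays connected when its cut is deleted. For finite $C$ and $D$, the sign characters satisfy
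\begin{equation}\label{sign}
\mathrm{sgn}_{C\#D}=\mathrm{sgn}_C\cdot\mathrm{sgn}_D\cdot\delta ,
\end{equation}
where $\delta(s)=\pm1$ depends only on the number of cut edges $(b,s)$ in $\Sigma$.

To find marked sets we use some standard facts about the boundary $\partial\Gamma$. The limit set $\partial H$ is nowhere dense, and $H$ acts freely and properly discontinuously on its complement. Since $\Gamma$ has no non-trivial finite normal subgroup, each $g\neq1$ has a nowhere dense fixed set. Finally, the pairs of fixed points of the elements of infinite order in any coset $gN$, with $N$ normal of finite index, are dense in $\partial\Gamma\times\partial\Gamma$. (Consider $u^mgu'^m$, with $u,u'\in N$.) The next lemma is the usual ping-pong argument; compare \cite{arzh,gitik}.

\begin{lemma}\label{pong}
Let $w_1,\ldots,w_r$ have infinite order, and suppose that their $2r$ fixed points lie in distinct $H$-orbits in $\partial\Gamma\setminus\partial H$. Then for all large $m$ the subgroup $\langle H,w_1^m,\ldots,w_r^m\rangle$ is quasiconvex, is the free product of $H$ and the $\langle w_i^m\rangle$, and contains no forbidden element.
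\end{lemma}

\textbf{Proof}. A reduced word in the free product gives a broken geodesic in $\Gamma$. Since no fixed point lies in $\partial H$, the Gromov product at a corner between an $H$-syllable and a power of some $w_i$ is bounded. Call an $H$-syllable short if its length is below a threshold which is large in terms of this bound and the hyperbolicity constant. There are finitely many short syllables. If two powers are adjacent, or are separated by a short syllable, then by hypothesis they point towards distinct boundary points, so the Gromov product there is also bounded independently of $m$. For large $m$, the local-to-global principle shows that all these paths are uniform quasigeodesics. This gives the first two assertions. It also shows that the elements outside $H$ have length tending to infinity with $m$, which gives the third. \hfill$\Box$

\subsection{An infinite cyclic cover.}

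Suppose that a $\Gamma$-set has a handle $\kappa_0$, and that $g$ fixes the point $\xi$. We write $f_g(\xi)$ for the signed number of times that the $g$-loop at $\xi$ crosses the cut of $\kappa_0$. By the proof of Lemma~\ref{twist}, this does not depend on the word chosen for $g$.

\begin{lemma}\label{cover}
There exist a finite transitive $\Gamma$-set $X$, a point $x_0\in X$, and a transitive action of $\Gamma$ on $X_\infty:=X\times\Z$ which covers the action on $X$ and commutes with the shift $\tau:(x,i)\mapsto(x,i+1)$, with the following properties.

{\rm (a)} $X_\infty$ has a handle $\kappa_0$ which projects to a handle of $X$.

{\rm (b)} Some $u\in\Gamma$ acts by $(x,i)u=(x,i+\theta_x)$, where the integers $\theta_x$ are distinct and $\theta_{x_0}\neq0$.

{\rm (c)} Some $g\in\Gamma$ acts trivially on $X_\infty$, while $f_g$ does not vanish identically on $\{x_0\}\times\Z$.
\end{lemma}

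\textbf{Proof}. For any subgroup $L\geq H$, the formula
$$\varphi_L(n):=\sum_{b\in H\backslash L}c(b,n)$$
defines a homomorphism $L\to\Z$. If $L$ has no forbidden element, then $\varphi_L(n)$ is the signed number of crossings of the cut by the $n$-loop at the base point of $L\backslash\Gamma$. In that case $\varphi_L(H)=0$, by the choice of $B$.

Consider the pairs $(\eta,\eta')$ in $\partial\Gamma\times\partial\Gamma$ for which the points $g_b\eta$, $g_b\eta'$ ($b\in B$) lie in distinct $H$-orbits outside $\partial H$. They form an open set, which is non-empty by Baire's theorem. So by Lemma~\ref{pong} there is an element $w$ such that $H$ and the conjugates $w_b:=g_bwg_b^{-1}$ generate a quasiconvex subgroup $P\leq\Gamma_0$, the free product of $H$ and the $\langle w_b\rangle$. By Theorem~\ref{sep}, $P$ is a retract of a subgroup $\Gamma_1$ of finite index.

Since $H$ and $H\langle\gamma\rangle$ are separable, $\Gamma$ has a normal subgroup $N\leq\Gamma_1$ of finite index such that $L_0:=NH$ has two properties. It contains no forbidden element; and each point of $H\backslash L_0\langle\gamma\rangle$ in the support of $c(\cdot,\gamma)$ lies in the orbit $o\langle\gamma\rangle$. If $m$ is the least positive integer with $\gamma^m\in L_0$, then (\ref{cross}) gives
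$$\varphi_{L_0}(\gamma^m)=\sum_{b\in H\backslash L_0\langle\gamma\rangle}c(b,\gamma)=\sum_{i\in\Z}c(o\gamma^i,\gamma)=1 .$$
Thus the restriction $\varphi$ of $\varphi_{L_0}$ to $N$ is non-zero.

Next compose the retraction with a homomorphism $P\to\Z$ which kills $H$ and takes distinct values on the $w_b$. Let $\psi$ be the restriction of the result to $N$. As $|B|\geq2$, we can choose the values so that $\psi$ is not a multiple of $\varphi$.

The group $\Gamma$ acts on $\mathrm{Hom}(N,\mathbb{Q})$ by $\chi^g(n):=\chi(gng^{-1})$. Let $L$ be the stabilizer of the pair $(\varphi,\psi)$, so that $L\geq L_0$. The homomorphisms $\psi^{g_b}$ are distinct, as we see by evaluating them on a power of $w$. Hence $L$ contains no forbidden element. For $g\in\Gamma$ and $n\in N$ we have
$$c(bg,n)-c(b,gng^{-1})=c(bgng^{-1},g)-c(b,g),$$
and the right side sums to zero over $b\in H\backslash L_0$. Letting $g$ run over a transversal for $L_0$ in $L$, we find that $\varphi_L=|L:L_0|\,\varphi$ on $N$.

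For a large integer $M$, the stabilizer of $\theta:=\psi+M\varphi$ is exactly $L$. By transfer, $\theta$ extends to a homomorphism $L\to\mathbb{Q}$, which we rescale to have image $\Z$. It kills $H\cap N$, and hence $H$. Put $X:=L\backslash\Gamma$, $x_0:=L$ and $X_\infty:=(\ker\theta)\backslash\Gamma$. Then (a) holds. Each $n\in N$ shifts the fibre over $Lg$ by $\theta^g(n)$. A group is not covered by the kernels of finitely many non-zero homomorphisms to $\Z$, so (b) follows.

Lastly, $\theta$ and $\varphi$ are linearly independent. Choose $n,n'\in N$ with $\theta(n)=0$, $\varphi(n)\neq0$ and $\theta(n')\neq0$. On the fibre over $x_0$, the function $f_n$ has finite support, and its values sum to $\varphi_L(n)\neq0$. The commutator $g:=[n,n']$ is trivial on $X_\infty$. On this fibre, $f_g$ is the difference between $f_n$ and a proper translate of $f_n$. This proves (c). \hfill$\Box$

\medskip

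The handles $\kappa_i:=\tau^i\kappa_0$ are pairwise disjoint. By (c), the two sides of $\kappa_0(B)$ are joined by a path which avoids the cut of $\kappa_0$; otherwise every loop would have crossing number $0$. So each cut edge can be bypassed by a path of bounded length. It follows that $X_\infty$ \emph{stays connected when we delete the cuts of any handles $\kappa_i$ which are far enough apart}. Likewise, for large $j$, the finite $\Gamma$-set
$$X_j:=X\times\Z/j\Z$$
stays connected when one cut is deleted.

\subsection{A word which acts in one place.}

Place a copy of a space $E$ at each point of $X_\infty$, and make finitely many of the handles $\kappa_i$ into sites. Then $g\in\Gamma$ carries $E_\xi$ to $E_{\xi g}$ by an automorphism $h(\xi,g)$ of $E$, its \emph{holonomy}. This is the product of the labels, or their inverses, met along the way. Let $\Lambda$ be the kernel of $\Gamma$ on $X_\infty$. Each $h(\xi,\cdot)$ is a homomorphism on $\Lambda$, and
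\begin{equation}\label{conj}
h(\xi u,u^{-1}gu)=h(\xi,u)^{-1}h(\xi,g)\,h(\xi,u)\qquad(g\in\Lambda,\ u\in\Gamma).
\end{equation}

\begin{lemma}\label{point}
Let $C$ be a marked set. There exist a prime $\ell\geq7$, two sites $\kappa_0,\kappa_d$, as far apart as we wish and with labels in $\mathrm{Alt}(\ell)$, a point $\omega\in\{x_0\}\times\Z$, and an element $w\in\Lambda$, such that

{\rm (a)} $w$ acts trivially on $C\#X_\infty$;

{\rm (b)} $h(\omega,w)\neq1$, while $h(\xi,w)=1$ for all $\xi\neq\omega$.

\noindent
The holonomies of $w$ are unchanged by adding further sites with arbitrary labels, provided that these are far enough from one another and from the first two.
\end{lemma}

\textbf{Proof}. Take $g$ as in Lemma~\ref{cover}(c). It moves only finitely many points of $C\#X_\infty$. After replacing $g$ by a power, which merely multiplies $f_g$ by a positive integer, we may assume that it moves none.

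Let $T$ be the support of $f_g$, say $T\subseteq X\times[-m,m]$. Let $\alpha$ and $\beta$ be the least and greatest $i$ with $(x_0,i)\in T$, and put $\omega:=(x_0,\beta)$. Replace the element $u$ of Lemma~\ref{cover}(b) by a large power. Then the $\theta_x$ differ pairwise by more than $4m$, and $d:=\beta-\alpha-\theta_{x_0}$ is as large in absolute value as we please. Over a point $x$, the set $(\tau^dT)u$ is obtained from $T$ by a shift through $\beta-\alpha+\theta_x-\theta_{x_0}$. Therefore
\begin{equation}\label{meet}
T\cap(\tau^dT)u=\{\omega\}.
\end{equation}

Choose primes $\ell>\ell'\geq5$ exceeding all values of $|f_g|$. Label $\kappa_0$ by an $\ell$-cycle and $\kappa_d$ by an $\ell'$-cycle. As $|d|$ is large, no $g$-loop meets both sites. So the holonomy of $g^{\ell'}$ has order $\ell$ on $T$ and is trivial elsewhere. Similarly, by (\ref{conj}), the holonomy of $u^{-1}g^\ell u$ has order $\ell'$ on $(\tau^dT)u$ and is trivial elsewhere. Put
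$$w:=[\,g^{\ell'},\,u^{-1}g^{\ell}u\,].$$
Then (a) is clear. In $\mathrm{Alt}(\ell)$ an $\ell$-cycle commutes only with its own powers, so (b) follows from (\ref{meet}).

Now add further sites, so far apart that a $w$-loop which meets one of them meets no other site. The holonomy of such a loop can be computed as if that site were the only one. But then $h(\xi,\cdot)$ maps $\Lambda$ into a cyclic group, and so kills the commutator $w$. \hfill$\Box$

\subsection{Generating the classical group.}

We need an elementary factorization.

\begin{lemma}\label{three}
If $V=U_1\perp U_2\perp U_3$ and $\dim U_2\geq2\dim U_1+6$, then
$$\Cl(V)=\Cl(U_2\perp U_3)\,\Cl(U_1\perp U_2)\,\Cl(U_2\perp U_3).$$
\end{lemma}

\textbf{Proof}. Given $g\in\Cl(V)$, we seek $y\in\Cl(U_2\perp U_3)$ and $y'\in\Cl(U_1\perp U_2)$ with $gyy'\in\Cl(U_2\perp U_3)$. For sets, let $y$ move $U_1g$ into $U_1\cup U_2$, and let $y'$ return it pointwise. In the other cases let $r:=\dim U_1$, and let $U$ be the projection of $U_1g$ to $U_2\perp U_3$.

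Suppose that there is a form. Then $U_2$ has Witt index at least $r+2$. The possibly degenerate space $U$ embeds isometrically in a sum of $r$ hyperbolic planes in $U_2$. By Witt's theorem, this embedding extends to an isometry $y$ of $U_2\perp U_3$. We correct its determinant, and its spinor norm or Dickson invariant, on two further hyperbolic planes. Now $U_1gy\subseteq U_1\perp U_2$. Witt's theorem gives an isometry $y'$ of this space for which $gyy'$ is trivial on $U_1$, and we correct $y'$ by an isometry of $U_2$.

Suppose that there is no form. Choose a subspace $U_3'$ of $(U_2\oplus U_3)\cap(U_2\oplus U_3)g$, with $\dim U_3'=\dim U_3$ and $U_3'\cap U=0$. Take $y$ with $Uy\subseteq U_2$ and $U_3'y=U_3$. Then $U_1gy\subseteq U_1\oplus U_2$, and $(U_2\oplus U_3)gy=U_2'\oplus U_3$ for a complement $U_2'$ to $U_1gy$ in $U_1\oplus U_2$. Let $y'$ undo $gy$ on $U_1$ and map $U_2'$ onto $U_2$. \hfill$\Box$

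\medskip

Fix a marked set $C$, and apply Lemma~\ref{point}. For large $j_1,j_2$ put
$$\Omega_1:=C\#X_{j_1},\qquad \Omega_2:=X_{j_2},$$
where $C$ is attached at the handle with index $\lfloor j_1/2\rfloor$. A point $\xi\in X_\infty$ has images $\xi_1\in\Omega_1$ and $\xi_2\in\Omega_2$. Given spaces $E_1,E_2$ of the same kind (and over the same field), let $V$ be the sum of one copy of $E_i$ for each point of $\Omega_i$, for $i=1,2$. We twist $\pi_0$ using sites of the following sort: each consists of the two images of one handle of $X_\infty$, and has its label in
$$K:=\Cl(E_1\perp E_2).$$

\begin{lemma}\label{fill}
There is a finite set of handles of $X_\infty$ with the following property. Let $j_1,j_2$ be large, and suppose that
\begin{equation}\label{gen}
\langle\Gamma_{\omega_1},\Gamma_{\omega_2}\rangle=\Gamma .
\end{equation}
Let $E_1,E_2$ have large dimensions, with ratio between $1/2$ and $2$. Then the corresponding sites can be labelled so that $\pi(\Gamma)\geq\Cl(V)$. Moreover, in every unitary representation of $\pi(\Gamma)$ we have
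\begin{equation}\label{control}
\|vy-v\|\leq M\max_{s\in S}\|v\pi(s)-v\|
\end{equation}
for all vectors $v$ and all $y\in\Cl(V)$, where $M$ is independent of $E_1,E_2$ and the field.
\end{lemma}

\textbf{Proof}. Below, `bounded' means bounded independently of $E_1,E_2$ and the field. Call a subset of $\pi(\Gamma)$ \emph{controlled} if (\ref{control}) holds for its elements, with $M$ bounded. Words of bounded length are controlled, as are products of boundedly many controlled sets.

\smallskip
\emph{The labels.} The space $E_1\perp E_2$ has a summand $E_0\perp\cdots\perp E_0$, with $\ell$ terms, of at least half its dimension. Permuting the terms embeds $\mathrm{Alt}(\ell)$ in $K$. We use the two sites of Lemma~\ref{point}, and put $z:=h(\omega,w)\in K$. Conjugating $z$ by the group $\Cl(E_0)$ of a term which it moves gives elements that are distinct modulo the centre $Z(K)$. Also $\log|K|/\log|\Cl(E_0)|$ is bounded in terms of $\ell$.

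By Theorem~\ref{known}, there are therefore $y_1,\ldots,y_t\in K$, with $t$ depending only on $\ell$, and a set $Y$ of at most $k_1$ products, each of at most $t$ of the conjugates $z^{y_i}$, such that the image of $Y$ in $K/Z(K)$ has Kazhdan constant at least $\varepsilon_1$. We add $t$ widely spaced sites, labelled $y_1,\ldots,y_t$.

Since $K$ is perfect, $Y$ generates $K$. Let $v$ be a unit vector in a non-trivial irreducible representation of $K$; this has degree at least $2$. The traceless part of the projection onto $\mathbb{C}v$ has Hilbert--Schmidt norm at least $1/\sqrt2$. It lies in a representation of $K/Z(K)$ without fixed vectors, and $y$ moves it by at most $2\|vy-v\|$. So $\sum_{y\in Y}\|vy-v\|^2\geq\varepsilon_1^2/8$. Summing over irreducible constituents, we see that $Y$ has Kazhdan constant at least $\varepsilon_1/\sqrt{8k_1}$ in $K$.

\smallskip
\emph{One copy of $K$.} Deleting the cuts of all the sites leaves $X_\infty$ connected. So for each $i$ there is a loop $u_i$ at $\omega$ which crosses the cut labelled $y_i$ once, positively, and meets the cuts of the sites nowhere else. Its holonomy is $y_i$. Choose a finite connected \emph{window} in $X_\infty$, containing these loops and all points within distance $2|w|$ of a site. None of these words depends on $j_1,j_2,E_1$ or $E_2$.

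For large $j_1,j_2$, the window embeds in both $\Omega_1$ and $\Omega_2$, far from $C$. Over it, $\pi$ acts on the spaces $E_{\xi_1}\perp E_{\xi_2}$ just as in $X_\infty$. Write $K_\xi:=\Cl(E_{\xi_1}\perp E_{\xi_2})$. A $w$-path in $\Omega_1$ or $\Omega_2$ which meets no site lifts to $C\#X_\infty$ or to $X_\infty$, and so is closed. By Lemma~\ref{point}, $\pi(w)$ is therefore the element $z$ of $K_\omega$; and $\pi(u_i^{-1}wu_i)$ is the element $z^{y_i}$ of $K_\omega$. Thus the copy of $Y$ in $K_\omega$ is controlled. By the bound on its Kazhdan constant, so is $K_\omega$.

\smallskip
\emph{The whole group.} Conjugation along paths in the window shows that each $K_\xi$ is controlled. Hence so is each $Z_s$, and so is $\pi_0(s)=Z_s^{-1}\pi(s)$. It follows that $\Cl(E_\eta\perp E_{\eta'})$ is controlled for every pair $(\eta,\eta')$ in the $\Gamma$-orbit of $(\omega_1,\omega_2)$. By (\ref{gen}), these pairs are the edges of a connected graph on $\Omega_1\cup\Omega_2$.

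We now add the summands of $V$ one at a time, along a spanning tree of this graph. Suppose that $\Cl(U)$ is controlled, where $U$ includes $E_\eta$ but not its neighbour $E_{\eta'}$. Split $E_{\eta'}$ into at most ten summands, each of dimension at most $\frac13\dim E_\eta$. Absorb these in turn by Lemma~\ref{three}, with $U_1$ the new summand and $U_2=E_\eta$. After boundedly many steps, $\Cl(V)$ is controlled. \hfill$\Box$

\subsection{Reaching every dimension.}

So far, $\dim V$ must be a multiple of $\gcd(|\Omega_1|,|\Omega_2|)$, and $\pi(\Gamma)$ might be slightly larger than $\Cl(V)$. We remove both defects by a preliminary use of the construction itself.

\begin{lemma}\label{degree}
There is a marked set $C_1$ on which $\Gamma$ acts by even permutations, with $|C_1|\equiv1\pmod{4|X|}$.
\end{lemma}

\textbf{Proof}. Let $N$ now denote the kernel of $\Gamma$ on $X$. Apply Lemma~\ref{pong} with one element $w_i$ from each coset of $N$, and with $m\equiv1\pmod{|\Gamma:N|}$. The resulting subgroup is separable, so it lies in a subgroup of finite index without forbidden elements. This gives a marked set $C$ whose point stabilizers are transitive on $X$.

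Form $\Omega_1,\Omega_2$ from this $C$, with $j_1$ large, and with $j_2$ a prime exceeding $|\Omega_1|$ and the number $|\theta_{x_0}|$ of Lemma~\ref{cover}. We claim that (\ref{gen}) holds. Let $Q$ be the coset space of $\langle\Gamma_{\omega_1},\Gamma_{\omega_2}\rangle$. There are equivariant maps $p_i:\Omega_i\to Q$ with $p_1(\omega_1)=p_2(\omega_2)$. Now $N$ induces a $j_2$-group on $\Omega_2$, and $|Q|\leq|\Omega_1|<j_2$. So $N$ is trivial on $Q$. As $N$ is transitive on the fibre of $\Omega_2$ over $x_0$, the map $p_2$ factors through an equivariant map $p:X\to Q$.

The map $p_1$ agrees with the lift of $p$ at $\omega_1$. Hence it does so on all of $X_{j_1}$, which is connected without its cut. Let $\kappa_C$ and $\kappa$ be the handles used to form $C\#X_{j_1}$. For a cut edge $(b,s)$ we have $\kappa_C(b)s=\kappa(bs)$ in $\Omega_1$, and so $p_1(\kappa_C(b))=p_1(\kappa(b))$. The same holds at $bs$. Thus the restriction of $p_1$ to $C$ respects the cut edges of the \emph{original} action on $C$, as well as all the other edges. A point stabilizer of $C$ consequently fixes a point of $Q$. But it is transitive on $X$, hence on $Q$. So $|Q|=1$, as claimed.

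Put $k:=2\gcd(|\Omega_1|,|\Omega_2|)$, and choose a large $n\equiv k\pmod{4|X|\,k!}$. Then $n=e_1|\Omega_1|+e_2|\Omega_2|$, with $|e_1-e_2|$ bounded independently of $n$. Lemma~\ref{fill}, applied to sets of sizes $e_1,e_2$, gives an action of $\Gamma$ on $n$ points whose image contains $\mathrm{Alt}(n)$. A handle of $\Omega_2$ away from the sites yields $e_2\geq k$ disjoint handles $\kappa^1,\kappa^2,\ldots$ in this action.

Let $C_1$ be the set of $k$-subsets of the $n$ points. It is transitive, and has the handle $b\mapsto\{\kappa^1(b),\ldots,\kappa^k(b)\}$. By the choice of $n$,
$$\binom nk\equiv\binom kk=1\pmod{4|X|},\qquad \binom{n-2}{k-1}\equiv\binom{k-2}{k-1}=0\pmod 2 .$$
A transposition induces $\binom{n-2}{k-1}$ transpositions on $C_1$, so the action is even. \hfill$\Box$

\medskip

\textbf{Proof of Theorem~\ref{main}}. Let $C:=C_1\#X_{j_0}$, where $j_0$ is a large multiple of $4$. Form $\Omega_1,\Omega_2$ from this marked set, with $j_1$ a large multiple of $4$ and $j_2$ a large power of $2$. Then $|\Omega_1|\equiv1\pmod{4|X|}$, so $|\Omega_1|$ is prime to $4|\Omega_2|$. Subgroups of coprime indices generate $\Gamma$, so (\ref{gen}) holds.

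Each element of $\Gamma$ acts on $X_j$ by shifting the fibres, through amounts which do not depend on $j$, and then applying $j$ copies of a permutation of $X$. So $\mathrm{sgn}_{X_j}$ is the same for all even $j$. Using (\ref{sign}) twice, we see that $\Gamma$ acts on $\Omega_1$ by even permutations.

Let $G$ be the central quotient of $\Cl(V')$, where $n=\dim V'$ is large. Write
$$n=e_1|\Omega_1|+e_2|\Omega_2|,$$
with $4\mid e_2$ and with $|e_1-e_2|$ bounded independently of $n$. Note that $e_1\equiv n\pmod2$. Choose $E_i$ of dimension $e_i$ and of the same kind as $V'$, with $E_2=E'\perp E'$. If there is a form, take $E'$ hyperbolic, and take $E_1$ in the Witt class of $V'$. Witt groups of finite fields have exponent dividing $4$, and $|\Omega_1|\equiv1\pmod4$. Hence $V\cong V'$.

Now take $\pi$ as in Lemma~\ref{fill}. Even permutations of the copies of $E_1$ lie in $\Cl(V)$. So do all permutations of the copies of $E_2$, being even permutations of copies of $E'$. The labels lie in $\Cl(V)$ too. Thus $\pi(\Gamma)=\Cl(V)$.

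Let $v$ be a vector in a unitary representation without fixed vectors. Its average over $\Cl(V)$ is $0$, so (\ref{control}) gives $\|v\|\leq M\max_s\|v\pi(s)-v\|$. Hence $S$ has Kazhdan constant at least $1/M$ in $\Cl(V)$, and therefore in $G$.

Finally, take a handle of $\Omega_2$ away from the sites. By the choice of $B$, each $g\in\mathcal{F}$ moves some summand over this handle to a different one. So $g$ survives in $G$. This completes the proof. \hfill$\Box$

\medskip

\noindent\textbf{Remarks}. Some condition on the rank is unavoidable: there are infinitely many $q$ for which $\mathrm{PSL}_2(q)$ is not a quotient of the $(2,3,7)$ triangle group \cite{macb}. Our proof gives no useful values for $n_0$ or $\varepsilon$.

\section{Polytopes and graphs from simple groups}

To apply Theorem~\ref{main} to polytopes, we need only make the epimorphism injective on the union of the groups of a facet and a vertex-figure. The intersection condition is then inherited.

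\subsection{Locally toroidal polytopes of type $\{3,6,3\}$.}

Let $W$ be the Coxeter group $[3,6,3]$, or its rotation subgroup. This is a lattice in the isometry group of $\mathbb{H}^3$, and is hyperbolic relative to its two cusp groups, the stabilizers $W_3$ of a facet and $W_0$ of a vertex. It is virtually compact special \cite[Ch.~17]{wise}. Since $W$ has no non-trivial finite normal subgroup, we can add an infinite cyclic subgroup $J$ to its list of peripheral subgroups \cite{amo,osinel}.

Let $N_i$ be normal of finite index in $W_i$, for $i=0,3$, and let $\Gamma$ be the quotient of $W$ by the normal closure of $N_0\cup N_3$. We use two theorems on such fillings. If the $N_i$ lie in certain fixed subgroups of finite index in the $W_i$, then $\Gamma$ is hyperbolic and virtually special \cite{eins}. If they avoid a certain finite set of non-trivial elements, then $J$ embeds in $\Gamma$ as a peripheral subgroup \cite{osin}, and so is almost malnormal there.

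Suppose that both conditions hold. A finite normal subgroup of $\Gamma$ centralizes an infinite subgroup of $J$; so it lies in $J$ and is trivial. If $\Gamma$ were virtually cyclic, then it would equal $J$, although it is generated by elements of finite order. Thus both parts of Theorem~\ref{main} apply to $\Gamma$.

We obtain the $N_i$ from the finite polytopes $\mathcal{Q}_m^{\pm1}$ of \cite{eis}, described in \cite[\S3.3]{mpsw}. For the Eisenstein integer $m=3s$, this polytope is regular, with facets $\{3,6\}_{(3s,0)}$ and vertex-figures $\{6,3\}_{(s,s)}$. For $m=3s(2-e^{2\pi i/3})$ it is chiral, with facets $\{3,6\}_{(6s,3s)}$ and vertex-figures $\{6,3\}_{(s,4s)}$. Let $N_i$ be the kernel of $W_i$ on this polytope. It consists of $s$th powers of translations. So both conditions above hold whenever $s$ is a multiple of a suitable integer $s_0$.

The group $\Gamma$ maps onto the group of $\mathcal{Q}_m^{\pm1}$, injectively on each of $W_0/N_0$ and $W_3/N_3$. These two finite subgroups therefore satisfy the intersection condition in $\Gamma$. They still do so in any quotient $G$ which is injective on their union. The polytope defined by $G$ is not self-dual, since its facets are not dual to its vertex-figures. In the second case it is chiral, because its facets are.

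The medial layer graph is the coset graph of $G$ with respect to two finite subgroups which generate $\Gamma$. These graphs are uniformly quasi-isometric to the Cayley graphs of Theorem~\ref{main}, and so they too are expanders. We have proved

\begin{theorem}\label{poly}
There is a positive integer $s_0$ such that, for each positive multiple $s$ of $s_0$, every simple group $G$ of sufficiently large degree is the automorphism group of

{\rm (a)} a regular $4$-polytope with facets $\{3,6\}_{(3s,0)}$ and vertex-figures $\{6,3\}_{(s,s)}$; and

{\rm (b)} a chiral $4$-polytope with facets $\{3,6\}_{(6s,3s)}$ and vertex-figures $\{6,3\}_{(s,4s)}$.

\noindent
The medial layer graphs are trivalent and semisymmetric, with $|G|/6$ and $|G|/3$ vertices, respectively. For fixed $s$, the polytopes can be chosen so that these graphs form a family of expanders.
\end{theorem}

\subsection{Maps, honeycombs and trivalent amalgams.}

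No filling is needed when the facets and vertex-figures are already finite. The symmetry group of a regular tessellation of hyperbolic space by compact cells is a word-hyperbolic Coxeter group without non-trivial finite normal subgroups. Theorem~\ref{main} also applies to every edge-transitive group of automorphisms of the trivalent tree with finite stabilizers, since such a group is virtually free. These are the groups classified by Djokovi\'c and Miller \cite{djm} and by Goldschmidt \cite{gold}. An epimorphism which is injective on a large enough ball preserves the stabilizers, and gives a simple trivalent quotient graph. So we obtain

\begin{theorem}
Fix any one of the following structures. Then every simple group $G$ of sufficiently large degree occurs as stated.

{\rm (a)} For a non-elementary, finitely generated Fuchsian group, $G$ is a quotient with torsion-free kernel. In particular, $G$ is a Hurwitz group.

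{\rm (b)} For a regular hyperbolic tessellation with compact cells, such as $\{p,q\}$ with $1/p+1/q<1/2$, or $\{3,5,3\}$, or $\{5,3,3,5\}$, $G$ is the automorphism group of a regular polytope with the same facets and vertex-figures.

{\rm (c)} For each of the $7$ Djokovi\'c--Miller and $15$ Goldschmidt amalgams, $G$ acts edge-transitively on a connected trivalent graph, with that amalgam of stabilizers.

\noindent
In each case the associated Cayley, flag or coset graphs can be taken to be expanders.
\end{theorem}

\subsection{Two generators.}

Babai, Kantor and Lubotzky \cite{bkl} showed that seven generators suffice to give every non-abelian finite simple group a Cayley graph of logarithmic diameter. The expanding generating sets of \cite{kln} are bounded in size, but larger. For groups of Lie type of bounded rank, a random pair of elements has Kazhdan constant bounded below, with probability tending to $1$, by the theorem of Breuillard, Green, Guralnick and Tao \cite{bggt}. Theorem~\ref{main}, applied to $\Z_2*\Z_3$, deals with unbounded rank. By the classification, only finitely many groups remain.

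\begin{theorem}
There is an absolute constant $\varepsilon>0$ such that every non-abelian finite simple group $G$ has a generating pair with Kazhdan constant at least $\varepsilon$, and hence with a Cayley graph of diameter $O(\log|G|)$. If $G$ has large degree, the generators can be taken to have orders $2$ and $3$, so that the graph is trivalent.
\end{theorem}

\noindent
\textbf{Some history}. Joining permutation actions along handles is Higman's method of coset diagrams, as developed in \cite{cond,ever}. Its use in building classical groups of large rank is due to Lucchini, Tamburini and Wilson \cite{ltw,lt}. Our handles come from the almost invariant sets of Sageev \cite{sage}, and Lemma~\ref{twist} is a combinatorial form of bending along a hypersurface. Separability was used to produce alternating quotients by Wilton \cite{wilt} and Buran \cite{buran}. The passage from expansion in a few subgroups to expansion in their product is the method of \cite{kass,kln}, and Lemma~\ref{three} is a simple relative of Nikolov's decomposition \cite{niko}.

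\end{document}
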